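\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{known}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\bK}{\mathbf K}
\newcommand{\bA}{\mathbf A}
\newcommand{\bG}{\mathbf G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Finiteness of modular varieties]{Finiteness of the modular varieties deduced from algebraic isomonodromic deformations}
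\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A flat rank two connection with Zariski dense monodromy comes either from a curve or from a quotient of a polydisc, whose dimension may be arbitrarily large. We prove two finiteness theorems which put no restriction on this dimension. First, for each $n$, finitely many monodromies occur among the primitive algebraic isomonodromic deformations on $\PP^1$ with $n$ poles and at least eleven parameters; an analogue holds in every genus. Second, letting the genus $g\le n$ and $n$ vary, finitely many trace fields occur among the primitive deformations with at least $g+n/2+35$ parameters. The coefficient $1/2$ is optimal, and we describe the only way in which finiteness can fail for smaller coefficients. The proofs combine the modular foliations with boundedness theorems from the minimal model program.
\end{abstract}
\maketitle

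\section{Introduction}

A modular variety is the quotient of a polydisc by an arithmetic lattice coming from a quaternion algebra over a totally real field. It carries a tautological flat projective connection of rank two. By Corlette--Simpson \cite{CS} and Loray--Pereira--Touzet \cite{LPT}, every rank two connection with Zariski dense monodromy which does not come from a curve is pulled back from such a variety.

In \cite{Co}, following examples of Mendes and Pereira \cite{MP}, Cousin obtains a modular surface attached to $\Q(\sqrt3)$ from an algebraic solution of Painlev\'e VI. One would like to know which modular varieties can be reached by algebraic isomonodromic deformations. For \emph{complete} deformations, those which dominate $M_{g,n}$, there is now a classification: see \cite{LT,Di,LLL,BM} in genus zero and \cite{BGMW} in positive genus. In particular a complete deformation with Zariski dense monodromy has genus zero and at most six poles.

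\emph{Partial} deformations are much more numerous. Cousin's connection lives on $\PP^2$ and has a polar curve of degree $7$. Restricting it to the rational curves of degree $a$ gives a deformation with $7a$ poles and $3a-1$ parameters. The finiteness theorems of Faltings \cite{Fa} and Deligne \cite{De} say little about such deformations, since they fix the curve and bound the degree of the trace field. Lam \cite{La} lets the curve vary, but still bounds the degree.

Our aim is to prove finiteness without any such bound. The vocabulary is fixed in Sections \ref{s:fam} and \ref{s:mod}; \emph{primitive} means that the general member is not a pull-back by a ramified covering of curves. Put
\[
\chi=2g-2+n,\qquad \kappa=\kappa(g,n)=\Big\lfloor \frac{\chi}{\max(1,n/12)}\Big\rfloor .
\]
Thus $\kappa\le 11$ if $g=0$, and $\kappa\le 35$ if $g\le n$.

\begin{theo}\label{A}
Fix $(g,n)$ with $\chi>0$. The primitive families of type $(g,n)$ with at least $\kappa$ parameters have finitely many monodromy representations, up to conjugation and the action of the mapping class group. In particular they have finitely many trace fields and quaternion algebras.
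\end{theo}

Some lower bound on the number of parameters is needed: Picard's solutions of Painlev\'e VI give infinitely many trace fields in type $(0,4)$. The second theorem deals with infinitely many types at once.

\begin{theo}\label{B}
Let $0<\varepsilon\le 1/2$. There is a finite set $\mathfrak A_\varepsilon$ of quaternion algebras over number fields with the following property. Consider a primitive family of any type $(g,n)$ with $g\le n$, having at least $g+\varepsilon n+\kappa$ parameters. Then
\begin{enumerate}
\item its quaternion algebra belongs to $\mathfrak A_\varepsilon$, or
\item the variety which it sweeps out in its modular variety is birationally fibred by rational curves carrying fewer than $2/\varepsilon$ poles.
\end{enumerate}
For $\varepsilon=1/2$ the second case does not occur. For every $\varepsilon<1/2$ it occurs with infinitely many trace fields.
\end{theo}

Both proofs consist in finding, inside the modular variety, a subvariety of dimension at least two which belongs to a bounded family. In these dimensions the connection is rigid, and finiteness follows. For quaternion algebras and trace fields we refer to \cite{MR}, and for modular foliations in higher dimension to \cite{RT}.

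\subsection{Algebraic isomonodromic deformations}\label{s:fam}

\begin{defi}
A \textbf{family of type $(g,n)$ with $\delta$ parameters} consists of
\begin{enumerate}
\item a smooth projective family $\pi:\cC\to B$ of connected curves of genus $g$, with $n$ disjoint sections of union $\cS$, where $B$ is smooth, irreducible, quasi-projective of dimension $\delta$ and $B\to M_{g,n}$ is quasi-finite;
\item a representation $\rho:\pi_1(\cC\setminus\cS)\to\PGL_2(\C)$ whose restriction to a fibre is Zariski dense and is non-trivial around each of the $n$ punctures.
\end{enumerate}
The punctures are the \textbf{poles}, and the restriction to a fibre is the \textbf{monodromy}. The family is \textbf{primitive} if the local system on a general fibre is not, on a Zariski open set, the pull-back of a local system by a map of curves of degree at least $2$.
\end{defi}

We freely shrink $B$ and replace it by finite \'etale covers. We write $(C,S)$ for a general fibre, and $\Gamma_0$ for the image of $\pi_1(C\setminus S)$. Traces of elements of $\PGL_2(\C)$ are those of lifts to $\SL_2(\C)$.

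\subsection{Modular varieties, modular foliations}\label{s:mod}

Let $\bA$ be a quaternion algebra over a totally real field $\bK$. Let $\Sigma$ be the set of real places where $\bA$ splits, and assume $N=|\Sigma|\geq1$. Put $\bG=\mathrm{Res}_{\bK/\Q}\PGL_1(\bA)$, and let $\Lambda\subset\bG(\Q)$ be an arithmetic lattice preserving $\HH^\Sigma$. The \textbf{modular variety} $X$ is the Baily--Borel compactification of $\Lambda\backslash\HH^\Sigma$. Modular forms of a suitable parallel weight embed it in a projective space \cite{BB}. Its \textbf{modular foliations} are defined by the forms $dz_\sigma$, $\sigma\in\Sigma$.

Removing the finitely many cusps and elliptic points gives an open set $X^\circ$, with a tautological $\PGL_2$-local system. An irreducible subvariety of $X$ is \textbf{generic} if the monodromy group of its smooth part in $X^\circ$ is Zariski dense in $\bG$. This group, viewed in $\PGL_2(\C)$, then determines $\bK$ and $\bA$.

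\begin{known}[{\cite[Theorem 1]{CS}, \cite[Theorem A]{LPT}}]\label{CS}
Let $V$ be smooth and quasi-projective, and let $\pi_1(V)\to\SL_2(\C)$ be a Zariski dense representation which does not projectively factor through an orbicurve. Then its traces are algebraic integers, and each of its Galois conjugates underlies a polarized complex variation of Hodge structure.
\end{known}

Consider a primitive family with $\delta\ge1$. After a base change and the removal of one more section, $\rho$ lifts to $\SL_2(\C)$, because an affine curve has no $H^2$ with finite coefficients. It does not factor through an orbicurve. Otherwise the general fibre would map to a fixed curve, with degree one by primitivity, and $(C,S)$ would have constant moduli. So Theorem \ref{CS} applies.

Let $\bK$ and $\bA$ be the invariant trace field and quaternion algebra of $\Gamma_0$; we call them the \textbf{trace field} and the \textbf{quaternion algebra} of the family. Every Galois conjugate is unitary or real, so $\bK$ is totally real. Since $\bK$ is generated by the numbers $\tr^2\gamma$, the group $\Gamma_0$ is Zariski dense in $\bG$, by Goursat's lemma. The squares of the lifts of its elements generate an order of $\bA$, which the image of $\rho$ normalizes. Hence this image lies in an arithmetic lattice $\Lambda$.

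For suitable identifications $\bA_\sigma\simeq M_2(\R)$, the Hodge structures give a holomorphic equivariant \textbf{period map} $(z_\sigma)_{\sigma\in\Sigma}$. It extends across the auxiliary section and induces an algebraic map $\cC\setminus\cS\to X$ \cite{Bo}. No $z_\sigma$ is constant on a fibre, since $\Gamma_0$ is Zariski dense. The closure $Y_0$ of the image is the \textbf{swept variety}. It is generic, and we put $k=\dim Y_0$.

The Hodge structure on an irreducible local system is unique up to a shift \cite{De}. It follows that primitivity amounts to $C\to X$ being birational onto its image. This image then determines $C$ and the set $S$. After shrinking $B$ we may therefore assume:
\begin{equation}\label{qf}
\text{only finitely many fibres of $\pi$ have a given image in $X$.}
\end{equation}
In particular $k\ge2$.

We record the local form of period maps. Suppose one is defined off a smooth divisor $\{t=0\}$, with local monodromy $\gamma\in\Lambda$. By the Schwarz lemma no component of $\gamma$ is hyperbolic. Riemann's extension theorem leaves three cases, in which $f_\sigma$ is holomorphic across the divisor.
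\begin{enumerate}
\item $\gamma=1$, and the period map extends.
\item $\gamma$ has finite order $m\ge2$. In disc coordinates centred at its fixed point, $w_\sigma=t^{\theta_\sigma}f_\sigma$, where $\theta_\sigma\in(0,1)$ has denominator $m$.
\item $\gamma$ is parabolic. Then $\Sigma$ contains all the places of $\bK$ at infinity. Sending the fixed cusp to $\infty$, we have $z_\sigma=\frac{\tau_\sigma}{2\pi i}\log t+f_\sigma$ with $\tau_\sigma>0$. We put $\theta_\sigma=0$ and $m=\infty$.
\end{enumerate}

\begin{defi}
A \textbf{model} of a generic subvariety $Y_0$ is a resolution $Y\to Y_0$ on which the preimage of $X\setminus X^\circ$ is a simple normal crossing divisor. We write $D=\sum D_j$ for the sum of the components with non-trivial local monodromy, $m_j$ for its order around $D_j$, and $\Delta=\sum(1-1/m_j)D_j$.
\end{defi}

The local system and the period map extend to $Y\setminus D$.

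\subsection{Strategy}

The source of finiteness is the following consequence of Theorem \ref{CS}.

\begin{lemm}\label{rigid}
Let $V$ range over a finite type family of smooth irreducible quasi-projective varieties. Consider the Zariski dense $\PGL_2$-local systems on these $V$ which are pulled back from some modular variety by a rational map whose image has dimension at least $2$. They have finitely many monodromy groups up to conjugation.
\end{lemm}

\begin{proof}
The family has finitely many topological types \cite{Ve}, so we may fix the group $\Pi=\pi_1(V)$. It suffices to show that the conjugacy class of each representation considered is an irreducible component of $\mathrm{Hom}(\Pi,\PGL_2)$.

Call a representation \emph{fibred} if, on some finite \'etale cover of $V$, it is trivial on a component of the general fibre of a non-constant map to a curve. Our representation is not fibred. Indeed, its period map would be bounded and single-valued on those fibres, hence constant on them, and its image would be at most a curve.

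Fibred representations form a countable union of Zariski closed sets, each defined by killing a finitely generated subgroup of $\Pi$. Zariski dense representations form an open set, since the others preserve one or two points of $\PP^1$ or have image of order at most $60$. Every representation lifts to $\SL_2(\C)$ on a subgroup of finite index, by residual finiteness. By Theorem \ref{CS}, the dense non-fibred ones thus have algebraic traces, and form countably many conjugacy classes. These classes are closed. They cover a very general part of any irreducible component which meets one of them, so such a component is a single class.
\end{proof}

To produce bounded families we use the following result.

\begin{known}[Hacon--McKernan--Xu; {\cite[Theorem 3.1]{HMX1} and \cite[Theorem 1.3]{HMX2}}]\label{HMX}
Fix $k$ and $v$. Consider the smooth projective simple normal crossing pairs $(Y,\Delta)$ of dimension $k$, with coefficients $1-1/m$, $2\le m\le\infty$, and $0<\vol(K_Y+\Delta)\le v$. There is a finite type family of pairs $(Z,E)$ such that each $Y$ is birational to some $Z$, with $E$ containing the strict transform of $\Delta$ and all the divisors of $Z$ contracted in $Y$.
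\end{known}

\begin{prop}\label{crit}
Fix $k\ge2$ and $v$. In all modular varieties taken together, the generic subvarieties of dimension $k$ having a model with $0<\vol(K_Y+\Delta)\le v$ have finitely many monodromy groups.
\end{prop}

\begin{proof}
The local system has trivial monodromy around every divisor of $Z_{\rm reg}\setminus E$, so it extends to this variety. Apply Lemma \ref{rigid}.
\end{proof}

In Section \ref{s:study} we use the modular foliations to show that $k\le\kappa$. If $\delta\ge\kappa$, the curves of the family must then meet each other, and this bounds a volume. In Section \ref{s:ref} the bounded variety is instead the fibre of a Mori fibration.

\section{Study of the swept variety}\label{s:study}

Fix a primitive family with $\delta\ge1$, satisfying \eqref{qf}.

\subsection{Degrees of the modular foliations}

Extend the line bundle $z_\sigma^*T_{\HH}$ across $\cS$ by the frames $t^{\theta_\sigma}\partial/\partial w_\sigma$ and $\partial/\partial z_\sigma$. Call the result $T_\sigma$. By the local forms, $dz_\sigma$ is a morphism $T_{\cC}(-\log\cS)\to T_\sigma$. If $\omega_\sigma$ is the area form of curvature $-1$ of the factor $\sigma$, the Chern--Weil formula gives
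\[
e_\sigma:=-\deg T_\sigma|_C=\frac1{2\pi}\int_{C\setminus S}z_\sigma^*\omega_\sigma+\sum_{p\in S}\theta_\sigma(p).
\]
This positive integer is a relative Euler class in the sense of \cite{DT}. As $dz_\sigma$ is non-zero on $C$, we have $e_\sigma\le\chi$. A bar will denote the mean over $\Sigma$.

\begin{prop}\label{pack}
We have $\bar e\ge\max(1,n/12)$.
\end{prop}

For parabolic poles this is a horoball estimate as in Bakker--Tsimerman \cite{BT}, who follow Hwang--To \cite{HT}. Poles of large finite order are the real difficulty, since all their $\theta_\sigma$ may be small. For them we exploit the places outside $\Sigma$.

\begin{proof}
Call an element of $\Gamma_0$ peripheral if it comes from a simple positive loop around a pole. For a peripheral $x$ of finite order $m$ and a real place $v$, write
\[
v(4-\tr^2x)=s_v^2=2-2c_v,\qquad s_v>0 .
\]
The $c_v$ run evenly through the conjugates of $\cos(2\pi/m)$. For $\sigma\in\Sigma$ we have $s_\sigma=2\sin\pi\theta_\sigma\le2\pi\theta_\sigma$.

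\emph{Step 1: active poles.} If some pole is parabolic, the active poles are the parabolic ones. Otherwise they are those whose order is not $2$, $3$, $5$ or $7$. An inactive pole has $\bar\theta\ge1/7$. In the second case this is clear. In the first case $\Sigma$ contains all the real places, so $\prod s_\sigma\ge1$ and $\bar\theta\ge1/2\pi$.

For an active $x$ of finite order we claim
\begin{equation}\label{compact}
\prod_{v\notin\Sigma}\frac{s_v^2}{2}\le \exp(5N/4).
\end{equation}
Let $\mu$ and $\phi$ be the functions of M\"obius and Euler. The mean of $c_v$ over all real places is $\mu(m)/\phi(m)$. So the mean of $c_v+c_v^2/4$ is non-negative when $\mu(m)\ge0$. When $\mu(m)=-1$ this mean is $(\phi(m)-9)/(8\phi(m))$ for odd $m$, and $(\phi(m)-7)/(8\phi(m))$ for even $m$. It is again non-negative, since $m\ne2,3,5,7$. Now $\log(1-c)\le-c-c^2/4$ on $[-1,1)$. Hence
\[
\sum_{v\notin\Sigma}\log(1-c_v)\le-\sum_{v\notin\Sigma}\Big(c_v+\frac{c_v^2}4\Big)
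\le\sum_{\sigma\in\Sigma}\Big(c_\sigma+\frac{c_\sigma^2}4\Big)\le\frac{5N}4 ,
\]
which is \eqref{compact}.

\emph{Step 2: disjoint regions.} The centre of an active $x$ is its fixed point in $\HH^\Sigma$, or its fixed cusp. Define functions on $\HH^\Sigma$ by
\[
h^x_\sigma=\tfrac12s_\sigma \exp(r_\sigma)\quad\text{or}\quad h^x_\sigma=\tau_\sigma/\im z_\sigma,
\qquad H^x=\Big(\prod_\sigma h^x_\sigma\Big)^{1/N}.
\]
The first formula is for $x$ of finite order, $r_\sigma$ being the distance to the centre in the factor $\sigma$.

Let $x,x'$ be active with different centres. Then $\iota=\tr[x,x']-2$ is a non-zero integer of $\bK$. Suppose first that they have finite order. If $d_\sigma$ is the distance between their fixed points in the factor $\sigma$, then
\[
|\iota|_\sigma=\tfrac14s_\sigma^2s_\sigma'^{\,2}\sinh^2d_\sigma\le(h^x_\sigma h^{x'}_\sigma)^2,
\]
because $d_\sigma\le r_\sigma+r'_\sigma$. At $v\notin\Sigma$ the hyperbolic sine is replaced by a sine, so $|\iota|_v\le s_v^2s_v'^{\,2}/4$. In the parabolic case put the centres at $\infty$ and $0$, with coordinates $z$ and $-1/z$. Then $|\iota|_\sigma=(\tau_\sigma\tau'_\sigma)^2\le(h^x_\sigma h^{x'}_\sigma)^2$, because $\im z\cdot\im(-1/z)\le1$.

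The norm of $\iota$ has absolute value at least $1$. With \eqref{compact} we get, in both cases and at every point,
\[
H^xH^{x'}\ge \exp(-5/4)>(\pi/6)^2 .
\]
For a centre $q$, let $\Omega_q$ be the union of the nested regions $\{H^x<\pi/6\}$, for $x$ active of centre $q$. The functions $\log H^x$ are uniformly Lipschitz. So the mutual distances of the $\Omega_q$ are bounded below by a positive number.

\emph{Step 3: area.} Normalize $dd^c$ by $dd^c\log|t|=\delta_0$. Given $q$, put
\[
u_\sigma=\log|w_\sigma|,\quad P_q=-\overline{\log(1-\exp 2u_\sigma)}
\qquad\text{or}\qquad
u_\sigma=-\im z_\sigma,\quad P_q=-\overline{\log(-u_\sigma)},
\]
according as $q$ is an interior point or a cusp. Then $dd^cP_q=\bar\omega/2\pi$. The function $P_q$ is convex and increasing in $u\in(-\infty,0)^\Sigma$, and $N\,\partial P_q/\partial u_\sigma$ equals $\cosh r_\sigma-1$, respectively $1/\im z_\sigma$.

Membership of $\Omega_q$ depends only on $u$. Let $Q_q$ be the supremum of the affine functions of $u$ tangent to $P_q$ at points outside $\Omega_q$. It is convex and increasing, hence subharmonic along the curve. It satisfies $Q_q\le P_q$, with equality outside $\Omega_q$. The difference $Q_q-P_q$ does not depend on the choice of coordinates. By Step 2, the sum $\varphi=\sum_q(Q_q-P_q)$ descends to a function on $C\setminus S$ with
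\[
\varphi\le0,\qquad \bar\omega/2\pi+dd^c\varphi\ge0 .
\]

Take an active pole $p$, with peripheral element $x$ and centre $q$. Put $\beta_\sigma=\theta_\sigma$, respectively $\beta_\sigma=\tau_\sigma/2\pi$, and
\[
\nu_p=\inf_{u'\notin\Omega_q}\langle\nabla P_q(u'),\beta\rangle .
\]
By the local forms, there are $u^0\in(-\infty,0)^\Sigma$ and $t_0>0$ such that $u\le u^0+\beta\log|t/t_0|$ for $|t|<t_0$. Every tangent function is increasing and is at most $P_q(u^0)$ at $u^0$. Therefore
\[
Q_q\le P_q(u^0)+\nu_p\log|t/t_0| .
\]
Near every pole, active or not, $\bar\omega/2\pi$ has a potential of the above form which is $O(\log\log|t|^{-1})$. So $\bar\omega/2\pi+dd^c\varphi$ extends to a positive measure on $C$, of total mass $\int\bar\omega/2\pi$, with an atom of mass at least $\nu_p$ at each active pole.

Finally, $\theta_\sigma\cosh r_\sigma\ge h^x_\sigma/2\pi$ when $x$ has finite order. In both cases, the inequality of arithmetic and geometric means gives
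\[
\bar\theta(p)+\nu_p\ \ge\ \inf_{u'\notin\Omega_q}\frac{\overline{h^x_\sigma}}{2\pi}\ \ge\ \frac{\pi/6}{2\pi}=\frac1{12}.
\]
Summing over all the poles gives $\bar e\ge n/12$.
\end{proof}

\subsection{Dimension}

We use the Ax--Schanuel theorem of Mok, Pila and Tsimerman \cite[Theorem 1.1]{MPT}, in the following form. Let $\tilde Y$ be an irreducible component of the preimage in $\HH^\Sigma$ of a subvariety $Y_0\subset X$, and let $W\subset(\PP^1)^\Sigma$ be algebraic. Every component of $W\cap\tilde Y$ of dimension greater than $\dim Y_0-\operatorname{codim}W$ lies in a proper weakly special subdomain.

\begin{lemm}\label{indep}
On a generic subvariety $Y_0$ of dimension $k$, any $k$ of the forms $dz_\sigma$ are generically independent.
\end{lemm}

\begin{proof}
Suppose that $(z_\sigma)_{\sigma\in I}$ has rank less than $k$ on $\tilde Y$, with $|I|=k$. Its fibres have positive dimension and are cut out by algebraic subvarieties of codimension $k$. So $\tilde Y$ is covered by proper weakly special subdomains of positive dimension.

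There are countably many of these. Indeed, each is an orbit of a non-trivial connected semisimple $\Q$-subgroup $\mathbf H\subset\bG$ which is normalized by the Hodge cocharacters of its points. As $\bG$ is $\Q$-simple, $\mathbf H_\C$ projects onto every factor $\PGL_2$ of $\bG_\C$. So $\mathbf H$ has trivial centralizer and contains these cocharacters. They fall into finitely many $\mathbf H(\R)^+$-conjugacy classes, and there are countably many $\mathbf H$.

By Baire's theorem $\tilde Y$ lies in one such subdomain, hence in a proper algebraic subvariety of $(\PP^1)^\Sigma$. But the Zariski closure of $\tilde Y$ is invariant under a Zariski dense subgroup of $\bG$, and $\bG(\C)$ is transitive on $(\PP^1)^\Sigma$. This is a contradiction.
\end{proof}

\begin{lemm}\label{dim}
We have $k\bar e\le\chi$. Consequently $k\le\kappa$.
\end{lemm}

\begin{proof}
Let $I$ consist of $k$ places with the largest $e_\sigma$. By Lemma \ref{indep}, the morphism $T_\cC(-\log\cS)|_C\to\bigoplus_{\sigma\in I}T_\sigma|_C$ is generically onto. Its source is an extension of the trivial bundle $T_bB\otimes\mathcal O_C$ by $T_C(-S)$, and it is non-zero on $T_C(-S)$. Restrict it to the preimage of a general subspace of $T_bB$ of dimension $k-1$, and take determinants. We obtain a non-zero map $T_C(-S)\to\bigotimes_{\sigma\in I}T_\sigma|_C$. Hence $\chi\ge\sum_Ie_\sigma\ge k\bar e$. The second assertion follows from Proposition \ref{pack}.
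\end{proof}

The proof of the first assertion uses neither primitivity nor the quasi-finiteness of $B\to M_{g,n}$.

\subsection{The log canonical class}

Finitely many divisors of $\cC$ dominate $B$ and are mapped into $X\setminus X^\circ$. Their valuations restrict to divisorial valuations of $\C(Y_0)$. Choose a model $Y$ on which the latter are all divisors.

After shrinking $B$, we have a morphism $\ev:\cC\to Y$, and the reduced divisor $\mathcal R=\ev^{-1}(D)$ is \'etale over $B$. Moreover $C$ meets $D$ only at smooth points of $D$. Put $R=\mathcal R\cap C$, a set which contains $S$. For $p\in R$ mapping to $D_j$, let $\mu_p$ be the order of contact. If $p\notin S$ the monodromy around $p$ is trivial, so
\begin{equation}\label{app}
m_j\mid\mu_p,\qquad\text{and in particular }\mu_p\ge2 .
\end{equation}
Intersection numbers with $C$ are degrees of pull-backs to $C$.

Let $\cN$ be the quotient of $\ev^*T_Y(-\log D)|_C$ by the saturation of $T_C(-R)$. It is a vector bundle of rank $k-1$. The next lemma is a logarithmic form of an argument of Arbarello and Cornalba \cite{AC}.

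\begin{lemm}\label{normal}
The space $T_bB$ embeds in $H^0(C,\cN)$ and generates $\cN$ generically. Moreover
\[
0\le\deg\cN\le2g-2+|R|-(K_Y+D)\cdot C,\qquad (K_Y+\Delta)\cdot C\le\chi .
\]
\end{lemm}

\begin{proof}
The differential $T_\cC(-\log\mathcal R)\to\ev^*T_Y(-\log D)$ is generically onto. It induces a map $T_bB\to H^0(C,\cN)$ whose image generates $\cN$ generically. If this map had a kernel for general $b$, we could integrate a local vector field lying in the kernel. Over an integral curve, $\ev$ would have rank one, so all the fibres would have the same image. This contradicts \eqref{qf}.

The bounds on $\deg\cN$ follow. By \eqref{app} we have $(D-\Delta)\cdot C\ge|R\setminus S|$, which gives the last inequality.
\end{proof}

\begin{lemm}\label{big}
The divisor $K_Y+\Delta$ is big.
\end{lemm}

\begin{proof}
For $I\subset\Sigma$ with $|I|=k$, the form $dz_I=\bigwedge_{\sigma\in I}dz_\sigma$ is non-zero on $Y$, by Lemma \ref{indep}. Let $F$ be a modular form of parallel weight $2a\binom{N-1}{k-1}$. Then $F\prod_I(dz_I)^{\otimes a}$ is $\Lambda$-invariant. It defines an $\ell$-canonical form on $Y\setminus D$, where $\ell=a\binom Nk$.

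If $m_j$ is finite, this form becomes holomorphic on the local cyclic cover of order $m_j$ along $D_j$. If $m_j=\infty$ it is logarithmic along $D_j$, since the $dz_\sigma$ are logarithmic and $F$ is bounded near the cusp. It is therefore a section of $\ell(K_Y+\Delta)$, for $a$ sufficiently divisible. The ratios of these sections are ratios of modular forms, and for large $a$ they generate $\C(Y_0)$.
\end{proof}

\subsection{Volume}

We now use the multiplicity estimate along chains of curves which Nadel, Campana and Koll\'ar--Miyaoka--Mori introduced for Fano manifolds; see \cite{KMM}.

\begin{prop}\label{vol}
Suppose $\delta\ge k$. Then some subfamily sweeps out a generic subvariety of dimension $k'$, with $2\le k'\le k$, which has a model satisfying $0<\vol(K_Y+\Delta)\le(k'\chi)^{k'}$.
\end{prop}

\begin{proof}
Among the subfamilies whose base has dimension at least that of their swept variety, choose one for which the latter is smallest. It has the same monodromy and still satisfies \eqref{qf}. We replace the family by this one and keep the notation. Thus $\delta\ge k\ge2$, and Lemmas \ref{normal} and \ref{big} apply. Let $U\subset\cC$ be the open set where $\ev$ is smooth.

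Let $W\subsetneq Y$ be an irreducible closed subvariety meeting $\ev(U)$. Choose a component $T$ of $U\cap\ev^{-1}(W)$. It dominates $W$, and
\[
\dim T=\dim W+\delta+1-k\ge\dim W+1 .
\]
So the closure $B'$ of $\pi(T)$ has dimension at least $\dim W$. The curves parametrized by $B'$ sweep out an irreducible closed variety $W^+$ containing $W$. By minimality, $W^+\ne W$. Starting from a point $y\in\ev(U)$, the operation $W\mapsto W^+$ therefore reaches $Y$ in at most $k$ steps.

Let $s$ be a non-zero section of a line bundle $M$ on $Y$, with multiplicity at least $\mu$ along $W$. We claim that it has multiplicity at least $\mu-M\cdot C$ along $W^+$. Take $p\in T$, let $C_p$ be the fibre through $p$, and let $j$ be the order of $\ev^*s$ along $C_p$. The normal bundle of $C_p$ in $\cC$ is trivial. So the leading term of $\ev^*s$ is a non-zero section of a sum of copies of $\ev^*M|_{C_p}$. It vanishes at $p$ to order at least $\mu-j$, whence $j\ge\mu-M\cdot C$. Smooth maps preserve multiplicities, and the sets $\ev(U\cap C_p)$ have dense union in $W^+$. The claim follows.

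Thus no non-zero section of $M$ has multiplicity greater than $k\,M\cdot C$ at $y$. Take $M=\ell(K_Y+\Delta)$ with $\ell$ sufficiently divisible. By Lemma \ref{normal},
\[
h^0(Y,\ell(K_Y+\Delta))\le\binom{k\ell\chi+k}{k}.
\]
This gives the upper bound on the volume. Lemma \ref{big} gives its positivity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Since $\kappa\ge1$, we have $\delta\ge1$, and Lemma \ref{dim} gives $\delta\ge\kappa\ge k$. By Propositions \ref{vol} and \ref{crit}, $\Gamma_0$ is conjugate to a subgroup of one of finitely many groups, which has the same invariant quaternion algebra as $\Gamma_0$. Fix an arithmetic lattice containing each of these groups. Allowing for the choice of a half-plane at each place, we see that $C$ has a period map to one of finitely many modular varieties $X$.

Embed such an $X$ by modular forms of weight $2a$. By the local forms, these pull back to sections of $\bigotimes_\sigma T_\sigma^{-a}$. So $C\to X$ has degree at most $a\sum e_\sigma\le aN\chi$. Non-constant maps of bounded degree from smooth $n$-pointed curves of genus $g$ to $X$ form a family of finite type. Stratify it so that the marked points and the preimage of the finite set $X\setminus X^\circ$ together form an \'etale cover of each stratum. On a connected stratum the pull-back of the tautological local system has constant monodromy, up to conjugation and homeomorphism. There are finitely many strata.
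\end{proof}

\section{Refinements}\label{s:ref}

The volume bound above grows with $n$. To let $n$ vary, we turn the number of parameters into a negativity statement for the canonical class of $Y$.

\subsection{A divisor which is not pseudo-effective}

\begin{lemm}\label{neg}
Let $0<\varepsilon\le1/2$. If $\delta\ge g+\varepsilon n+\kappa$, then $K_Y+\varepsilon D$ is not pseudo-effective.
\end{lemm}

\begin{proof}
Let $\cN'\subset\cN$ be the subsheaf generated by $T_bB$. It is a globally generated bundle of rank $k-1$. So $k-2$ general sections span a trivial subbundle, whose quotient is a line bundle $L$ with $\deg L\le\deg\cN$. Lemmas \ref{normal} and \ref{dim} give
\[
h^0(L)\ge\delta-k+2\ge g+\varepsilon n+2 .
\]
Thus $L$ is non-special, and $\deg L\ge2g+1+\varepsilon n$. By Lemma \ref{normal} again,
\[
K_Y\cdot C\le-3-\varepsilon n-\sum_{p\in R}(\mu_p-1).
\]
Adding $\varepsilon D\cdot C=\varepsilon\sum\mu_p$, we get
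\[
(K_Y+\varepsilon D)\cdot C\le-3-(1-\varepsilon)\sum_{p\in S}(\mu_p-1)-\sum_{p\in R\setminus S}\big((1-\varepsilon)\mu_p-1\big).
\]
The right side is negative by \eqref{app}. As the curves $C$ cover $Y$, the lemma follows.
\end{proof}

\subsection{The Mori fibration}

We need two more results. By \cite[Corollary 1.3.3]{BCHM}, a projective $\Q$-factorial klt pair whose log canonical divisor is not pseudo-effective has a minimal model program ending with a Mori fibre space. By Birkar \cite[Theorem 1.1]{Bi}, the projective varieties $\Phi$ of given dimension which carry a $\frac12$-lc pair $(\Phi,\Theta)$ with $-(K_\Phi+\Theta)$ nef and big form a bounded family.

\begin{proof}[Proof of Theorem \ref{B}, except the last assertion]
The pair $(Y,\varepsilon D)$ is $\frac12$-lc. By Lemma \ref{neg}, its minimal model program gives a birational contraction $Y\dashrightarrow Y'$ and a Mori fibration $Y'\to Z$. Let $\Phi$ be a general fibre, and $D_\Phi$ the restriction to it of the strict transform of $D$. The pair $(\Phi,\varepsilon D_\Phi)$ is $\frac12$-lc, and $-(K_\Phi+\varepsilon D_\Phi)$ is ample.

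Every divisor of $Y'$ is a divisor of $Y$, so the local system is defined on $\Phi^\circ=\Phi_{\rm reg}\setminus D_\Phi$. The map $\Phi\dashrightarrow X$ is birational onto its image. The monodromy group $\Gamma_\Phi$ of $\Phi^\circ$ is non-trivial, since the period map is not constant on $\Phi^\circ$. It is normal in the monodromy group of $Y$, since $\Phi$ is the general fibre of a fibration. As $\bG$ is adjoint and $\Q$-simple, $\Gamma_\Phi$ is Zariski dense in $\bG$. It therefore determines $\bK$ and $\bA$.

Suppose $\dim\Phi\ge2$. We have $\dim\Phi\le k\le35$, so $\Phi$ lies in a bounded family by Birkar's theorem. The degree of $D_\Phi$ is at most $1/\varepsilon$ times that of $-K_\Phi$. Hence the $\Phi^\circ$ lie in a finite type family depending only on $\varepsilon$. By Lemma \ref{rigid} there are finitely many groups $\Gamma_\Phi$. Their quaternion algebras form the set $\mathfrak A_\varepsilon$.

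Suppose $\dim\Phi=1$. Then $\Phi\simeq\PP^1$ and $\varepsilon\deg D_\Phi<2$, which is case (2). If moreover $\varepsilon=1/2$, there are at most three poles on $\Phi$, and exactly three since $\Gamma_\Phi$ is Zariski dense. The first assertion of Lemma \ref{dim}, applied to the family of these fibres, then gives $k\le1$. This contradicts $k\ge2$.
\end{proof}

\subsection{Picard's solutions}

It remains to show that the coefficient $1/2$ cannot be lowered. The $\SL_2$-character variety of the four-punctured sphere with local traces $(2,2,2,-2)$ is the Cayley cubic $x^2+y^2+z^2+xyz=4$. Its points
\[
(-2\cos\alpha,\,-2\cos\beta,\,-2\cos(\alpha+\beta)),\qquad\alpha,\beta\in\pi\Q,
\]
have finite mapping class group orbits \cite{CL}. Up to Okamoto transformations they correspond to Picard's algebraic solutions; the local systems are those studied by Lam and Litt \cite{LL}. At a smooth point of the cubic, the representation is irreducible with four parabolic poles, hence Zariski dense. Each such orbit thus gives a family of type $(0,4)$ over a finite cover $B$ of $M_{0,4}$. Its trace field contains $\cos2\alpha$, so infinitely many fields occur.

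If $\bK\ne\Q$, the representation does not factor through an orbicurve $O$. Suppose it did, and give $O$ the orders of the local monodromies. The fibres would map to $O$ with some degree $d\geq2$ and at least one free branch point. The Riemann--Hurwitz formula would give $d\,|\chi(O)|\le1$, while $O$ would have at least $4/d$ cusps. This leaves only the signatures $(2,3,\infty)$, $(2,4,\infty)$ and $(2,\infty,\infty)$, for which $\bK=\Q$. Hence, for $\bK\neq\Q$, Theorem \ref{CS} provides a generically finite period map on the surface $\bar B\times\PP^1$.

Let $g$ be the genus of $\bar B$, and consider the graphs of the maps $\bar B\to\PP^1$ of large degree $a$. They depend on $2a+1-g$ parameters. A general graph is a general member of a very ample linear system. So it carries $n=4a+O(1)$ poles, has the full monodromy group by Lefschetz's theorem, and is mapped birationally onto its image by the period map. By uniqueness of period maps, only finitely many general graphs give the same pointed curve. We obtain primitive families with fixed genus and trace field, and with
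\[
\delta=n/2+O(1)\qquad(a\to\infty).
\]
For any $\varepsilon<1/2$ they eventually satisfy the hypotheses of Theorem \ref{B}. As $\mathfrak A_\varepsilon$ is finite, case (2) occurs with infinitely many trace fields. This completes the proof of Theorem \ref{B}. \qed

\section{Conclusion}

We have not proved finiteness for all partial deformations. The argument for Theorem \ref{A} works whenever $\delta\ge k$, that is, whenever infinitely many curves of the family pass through a general point of the swept variety. It says nothing about rigid curves, or about the families with $k=\delta+1$, which include Picard's. In genus zero, the case of positive dimension left open is $2\le\delta\le10$. We do not know whether infinitely many trace fields occur there for a fixed $n$.

We also do not know whether case (2) of Theorem \ref{B} can be absorbed into a finite list when $g=0$, since in our examples the genus is that of the Painlev\'e curve $\bar B$. Finally, the proofs give no usable bound on the finite lists. Determining $\mathfrak A_{1/2}$ would call for explicit birational models of modular foliations, such as those of \cite{MP,Co}.

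\end{document}
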